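\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\ext}{\operatorname{Ext}}
\newcommand{\teich}{\mathcal{T}}
\newcommand{\pml}{\mathcal{PML}}
\newcommand{\tor}{\mathcal{I}}
\newcommand{\ray}{\boldsymbol{r}}
\newcommand{\mv}{\boldsymbol{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Sieg}{\mathfrak{H}_g}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Ergodic decomposition]{Ergodic decomposition of the actions of the Torelli group and other normal subgroups of the mapping class group}
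\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the ergodic decomposition of the action of the Torelli group on the Thurston boundary with respect to the Thurston measure class. Along almost every Teichm\"uller ray, the period matrices converge in the visual compactification of the Siegel upper half-space, and the ergodic components are the fibers of this limit. Equivalently, two typical rays end in the same component exactly when they stay sublinearly close in Torelli space. We obtain an analogous description for every term of the Johnson filtration and, in genus at least three, for the kernel of every integral linear representation.

We also prove that a normal subgroup acts ergodically if and only if typical rays escape sublinearly in its quotient of Teichm\"uller space. Finally, for surfaces with three punctures, we exhibit a non-ergodic subgroup whose quotient carries no nonconstant bounded pluriharmonic function.
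\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonsingular group action has two basic decompositions. The Hopf decomposition separates recurrent from wandering behavior, and the ergodic decomposition describes all invariant sets. For a subgroup of the mapping class group acting on the Thurston boundary, one would like to read both from the geometry of its quotient of Teichm\"uller space.

Miyachi \cite{MiyachiHopf} did this for the Hopf decomposition, in terms of horospherical limit sets and Dirichlet polyhedra. For an infinite normal subgroup, that decomposition is trivial, since the action is conservative by a theorem of Choi, Gekhtman, Yang, and Zheng \cite{CGYZ}. The ergodic decomposition need not be trivial. The full group acts ergodically \cite{Masur82}, but the Torelli group does not, as Miyachi showed using radial limits of the period map \cite{MiyachiBounded}. The problem of finding its ergodic decomposition is posed in \cite[\S1.5]{MiyachiSurvey}. The same survey asks how ergodicity is related to the function theory of the quotient. In particular, it leaves open whether the absence of bounded pluriharmonic functions implies ergodicity \cite[Table~1]{MiyachiSurvey}. We answer both questions.

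For covers of compact negatively curved manifolds, harmonic functions and random walks provide the model. Lyons and Sullivan \cite{LS} proved that non-amenable covers carry nonconstant bounded harmonic functions, and Kaimanovich \cite{Kai86} characterized the Liouville property by entropy and by the rate of escape. For random walks on groups, there are the entropy criteria of \cite{KV,Kai00}, the identification of Poisson boundaries of discrete matrix groups with spaces of flags \cite{Led,Kai00}, and the drift theorem of Karlsson and Ledrappier \cite{KL}. Entropy was applied to the ergodicity of cocycles over non-Markov systems by Kaimanovich and Schmidt \cite{KS}. Our method is modeled on these works.

The closest result for the mapping class group is the recent theorem of Eskin and Rafi \cite{ER} that the Thurston measure is stationary for a random walk with an exponential moment. Together with the results just cited, it should give a second route to Theorem~\ref{thm:torelli}(b), although we have not seen this observed. We use no random walk and work directly with the Teichm\"uller geodesic flow.

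\subsection{Main results}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$. We write $\Gamma$ for its mapping class group, $\teich_g$ for its Teichm\"uller space, $d_T$ for the Teichm\"uller distance, and $\pml_g$ for the Thurston boundary. Null sets in $\pml_g$ always refer to the Thurston measure class. The Teichm\"uller ray from $x$ in direction $\lambda\in\pml_g$ is denoted by $\ray_x^\lambda$. We fix a basepoint $o\in\teich_g$ and put $\ray^\lambda=\ray_o^\lambda$. For a normal subgroup $N$ of $\Gamma$, the distance in $\teich_g/N$ is
\[
d_N(x,x')=\inf_{n\in N}d_T(x,nx').
\]

\subsubsection{The Torelli group}
Let $\tor_g$ be the Torelli group, and let $\Pi\colon\teich_g\to\Sieg$ be the period map into the Siegel upper half-space. The Weyl chambers in the visual boundary of $\Sieg$ correspond to the complete isotropic flags $F_1\subset\dots\subset F_g$ in $H^1(\Sigma_g;\R)$.

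\begin{theorem}[Ergodic decomposition of the Torelli group]
\label{thm:torelli}
There are a $\Gamma$-invariant conull Borel set $\cE\subset\pml_g$ and an equivariant Borel map $\cF$ from $\cE$ to the space of complete isotropic flags with the following properties.
\begin{itemize}
\item[(a)] For $\lambda\in\cE$ and $x\in\teich_g$, the point $\Pi(\ray^\lambda_x(t))$ converges in the visual compactification of $\Sieg$ to a point of the open chamber $\cF(\lambda)$.
\item[(b)] Modulo null sets, the $\tor_g$-invariant measurable subsets of $\pml_g$ are exactly the sets $\cF^{-1}(A)$, where $A$ is a Borel set of flags.
\item[(c)] For $\lambda,\lambda'\in\cE$, we have $\cF(\lambda)=\cF(\lambda')$ if and only if
\[
d_{\tor_g}(\ray^\lambda(t),\ray^{\lambda'}(t))=o(t)\qquad(t\to\infty).
\]
\end{itemize}
\end{theorem}

Thus the ergodic components of $\tor_g$ are the conditional measures on the fibers of $\cF$. The flag $\cF(\lambda)$ is the Oseledets flag of the Kontsevich--Zorich cocycle, so (a) is a consequence of known results on that cocycle. The main assertion is (b), which says that there is no other invariant.

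The next corollary relates $\cF$ to the radial limits studied in \cite{MiyachiBounded,MiyachiHopf}. Recall that the Shilov boundary of the Siegel disk is the Grassmannian of real Lagrangian subspaces.

\begin{corollary}[The space of ergodic components]
\label{cor:components}
The distribution of $\cF$ has no atoms. For $\lambda\in\cE$, the radial limit of the period map in the closed Siegel disk is the Lagrangian member $F_g$ of $\cF(\lambda)$. If $g\ge21$, the distributions of $F_g$ and of $\cF$ are singular with respect to Lebesgue measure.
\end{corollary}

We do not address whether $F_g$ alone determines $\cF$ almost everywhere.

\subsubsection{Kernels of integral representations}
Let $\rho\colon\Gamma\to\GL_d(\Z)$ be a homomorphism. Choose $\gamma_t\in\Gamma$ so that $\gamma_to$ is an orbit point nearest to $\ray^\lambda(t)$. The \emph{Oseledets flag} $\cF_\rho(\lambda)$ is the filtration of $\R^d$ by the exponential growth rate of $|\rho(\gamma_t)^{-1}v|$.

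\begin{theorem}[Ergodic decomposition of kernels]
\label{thm:kernel}
Let $\rho\colon\Gamma\to\GL_d(\Z)$ be a homomorphism. If $g=2$, assume that the eigenvalues of the images of Dehn twists are roots of unity. Then $\cF_\rho$ is defined almost everywhere. If $N$ is a normal subgroup of $\Gamma$ that has finite index in $\ker\rho$, then the $N$-invariant measurable sets are, modulo null sets, exactly the preimages of Borel sets under $\cF_\rho$.
\end{theorem}

It follows that the invariant sets of any subgroup $G\supset\ker\rho$ come from the action of $\rho(G)$ on flags. Let $\cJ_k$ be the $k$-th term of the Johnson filtration, so that $\cJ_1=\tor_g$ and $\cJ_2$ is the Johnson kernel.

\begin{corollary}[The Johnson filtration]
\label{cor:johnson}
For $g\ge2$ and $k\ge1$, the ergodic components of $\cJ_k$ are given by the Oseledets flag of the representation $\rho_k$ defined in \S\ref{subsec:johnson}. For $g\ge3$, the ergodic decomposition of the Johnson kernel is strictly finer than that of the Torelli group.
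\end{corollary}

\subsubsection{Characterization of ergodicity}
For normal subgroups, ergodicity has a purely metric description.

\begin{theorem}[Geometric characterization of ergodicity]
\label{thm:ergodic}
A normal subgroup $N$ of $\Gamma$ acts ergodically on $\pml_g$ if and only if $d_N(o,\ray^\lambda(t))=o(t)$ for almost every $\lambda$. In this case, $\Gamma/N$ is amenable. Otherwise, the space of ergodic components of $N$ has no atoms.
\end{theorem}

An ergodic subgroup has no nonconstant invariant bounded pluriharmonic function \cite{MiyachiSurvey}. Oseledets flags show that the converse fails.

\begin{theorem}[Pluriharmonic functions do not detect ergodicity]
\label{thm:pluri}
For every $g\ge2$, the mapping class group of the surface $\Sigma_{g,3}$ with three punctures has a subgroup $G$ that is not ergodic on $\pml_{g,3}$, although every $G$-invariant bounded pluriharmonic function on $\teich_{g,3}$ is constant.
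\end{theorem}

\subsubsection{Outline of the proofs of the main theorems}
Let $Z$ be the space of ergodic components of $N$, and let $Y$ be a candidate for it, such as a space of flags. The ratio of the Poisson kernels of $Z$ and $Y$ defines a cocycle over the Teichm\"uller geodesic flow. We show that its mean is positive unless $Z=Y$. The geometric inputs are Minsky's inequality, Masur's theorem on asymptotic rays, and the orbit counting theorem of \cite{ABEM}.

On the other hand, the mean cannot be positive if a point of $Y$ locates the ray in $\teich_g/N$ up to subexponentially many choices. For the kernel of an integral representation, the Oseledets flag does this, because there are only polynomially many integer matrices of bounded norm.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:criterion} proves the entropy criterion, which is applied to integral representations in \S\ref{sec:kernel} and to the Torelli group and the Johnson filtration in \S\ref{sec:torelli}. Theorems~\ref{thm:ergodic} and~\ref{thm:pluri} are proved in \S\ref{sec:ergodic}.

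\section{Notation and preliminaries}
\label{sec:prelim}

Put $\delta=6g-6$. We use the same letter for a measured lamination and its projective class whenever a formula is homogeneous. The letter $C$ denotes constants that may change from line to line.

\subsection{Extremal length and Thurston measure}
For the following background, see \cite[\S2]{MiyachiHopf} and \cite[\S2]{ABEM}. Extremal length satisfies
\[
\ext_{x'}(\lambda)\le e^{2d_T(x,x')}\ext_x(\lambda),\qquad
\ext_{\ray_x^\lambda(t)}(\lambda)=e^{-2t}\ext_x(\lambda).
\]
The normalized Thurston measures $\nu^x$ on $\pml_g$ are nonatomic probability measures with $\gamma_*\nu^x=\nu^{\gamma x}$ and
\begin{equation}
\label{eq:RN}
\frac{d\nu^{x'}}{d\nu^x}(\lambda)=\left(\frac{\ext_x(\lambda)}{\ext_{x'}(\lambda)}\right)^{\delta/2}\le e^{\delta d_T(x,x')}.
\end{equation}
Minsky's inequality \cite{Minsky} states that $i(\lambda,\lambda')^2\le\ext_x(\lambda)\ext_x(\lambda')$. The function
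\[
I(\lambda,\lambda')=\frac{i(\lambda,\lambda')^2}{\ext_o(\lambda)\ext_o(\lambda')}
\]
is continuous on $\pml_g\times\pml_g$.

Let $\pml^*$ be the set of uniquely ergodic, essentially complete laminations. It is invariant and conull \cite{Masur82}, and $I$ is positive on pairs of distinct points of $\pml^*$. By Masur's theorem \cite{Masur80}, rays with the same direction $\lambda\in\pml^*$ are asymptotic. Comparing extremal lengths determines the time shift:
\begin{equation}
\label{eq:asymptotic}
d_T\bigl(\ray_x^\lambda(t),\ray_{x'}^\lambda(t+s)\bigr)\to0\quad(t\to\infty),
\qquad e^{2s}=\ext_{x'}(\lambda)/\ext_x(\lambda).
\end{equation}
Finally, the orbit counting theorem of \cite{ABEM} gives
\begin{equation}
\label{eq:count}
\#\{\gamma\in\Gamma\mid d_T(o,\gamma o)\le t\}\le Ce^{\delta t}\qquad(t\ge0).
\end{equation}

\subsection{The Teichm\"uller geodesic flow}
Let $\pi\colon\cQ\to\teich_g$ be the bundle of quadratic differentials of unit area, and let $g_t$ be the geodesic flow. A point $q\in\cQ$ has forward and backward endpoints $\lambda^\pm(q)$, with $\pi g_{\pm t}q=\ray_{\pi q}^{\lambda^\pm(q)}(t)$ for $t\ge0$. In the coordinates given by the two endpoints and time, the Masur--Veech measure is a constant multiple of
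\[
I(\lambda^+,\lambda^-)^{-\delta/2}\,d\nu^o(\lambda^+)\,d\nu^o(\lambda^-)\,dt
\]
(see \cite[\S2.3]{ABEM} and \cite[\S7]{MiyachiHopf}). It induces a probability measure $\mv$ on $\Omega=\cQ/\Gamma$, for which the flow is mixing \cite{Masur82,Veech}. The involution $q\mapsto-q$ preserves $\mv$ and reverses the flow.

Let $B(o,R)$ be the closed ball of radius $R$, and let $K_R\subset\Omega$ be the image of $\pi^{-1}B(o,R)$. Over this ball, $I(\lambda^+,\lambda^-)\ge e^{-4R}$, and each geodesic spends time at most $2R$. Hence, for measurable $E\subset\pml_g$,
\begin{equation}
\label{eq:marginal}
\mv\bigl(\text{image of }\{q\mid\pi q\in B(o,R),\ \lambda^+(q)\in E\}\bigr)\le C_R\,\nu^o(E).
\end{equation}
By Birkhoff's theorem, the ratio of successive integer return times to $K_R$ tends to one almost surely. Together with \eqref{eq:asymptotic}, this gives
\begin{equation}
\label{eq:depth}
d_T(\ray^\lambda(t),\Gamma o)=o(t)\quad\text{for almost every }\lambda.
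\end{equation}
We quote \eqref{eq:count} only for closed surfaces. The other facts above hold equally for punctured surfaces, with $\delta$ the real dimension of Teichm\"uller space.

\subsection{Factors}
A \emph{factor} is a standard Borel $\Gamma$-space $Y$ with a measurable map $y\colon\pml_g\to Y$ that is equivariant almost everywhere. We identify factors that define the same $\sigma$-algebra modulo null sets, and we regard sets and functions on $Y$ as sets and functions on $\pml_g$. Every $\Gamma$-invariant sub-$\sigma$-algebra comes from a factor. In particular, the invariant sets of a normal subgroup $N$ define a factor, the \emph{space of ergodic components} of $N$.

Let $\E^x[\,\cdot\mid Y]$ denote conditional expectation with respect to $\nu^x$, and put
\[
k_Y(x,x';\cdot)=\E^x[d\nu^{x'}/d\nu^x\mid Y].
\]
This is the density of $\nu^{x'}$ with respect to $\nu^x$ on the $\sigma$-algebra of $Y$.

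A factor $Z$, with map $z$, \emph{extends} $Y$ if its $\sigma$-algebra contains that of $Y$. In this case, set $u=k_Z/k_Y$. Then
\begin{equation}
\label{eq:u}
\begin{gathered}
u(x,x';\lambda)\,u(x',x'';\lambda)=u(x,x'';\lambda),\qquad
u(\gamma x,\gamma x';\gamma\lambda)=u(x,x';\lambda),\\
|\log u(x,x';\lambda)|\le2\delta\,d_T(x,x').
\end{gathered}
\end{equation}
We first choose versions for points in a countable dense invariant subset of $\teich_g$ and then extend by continuity. Thus \eqref{eq:u} holds for all $x,x',x''$ and all $\lambda$ in one invariant conull set. For bounded $Z$-measurable $\varphi$, Bayes' formula reads
\begin{equation}
\label{eq:bayes}
\E^{x'}[\varphi\mid Y]=\E^x[\varphi\,u(x,x';\cdot)\mid Y].
\end{equation}
In particular, $\E^x[u(x,x';\cdot)\mid Y]=1$.

\section{An entropy criterion for ergodic components}
\label{sec:criterion}

\subsection{Statement of the criterion}
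The following theorem is a counterpart, for the geodesic flow, of Kaimanovich's ray criterion for random walks \cite{Kai00}.

\begin{theorem}[Approximation criterion]
\label{thm:criterion}
Let $N$ be a normal subgroup of $\Gamma$, and let $Y$ be a factor on which $N$ acts trivially. Suppose that for each $\epsilon>0$ there are sets $A_n(y)\subset\Gamma/N$, depending measurably on $y\in Y$, such that the following hold for almost every $\lambda$ and all sufficiently large integers $n$:
\begin{itemize}
\item[(i)] $\#A_n(y(\lambda))\le e^{\epsilon n}$;
\item[(ii)] $d_T(\ray^\lambda(n),\gamma o)\le\epsilon n$ for some $\gamma$ with $\gamma N\in A_n(y(\lambda))$.
\end{itemize}
Then $Y$ is the space of ergodic components of $N$.
\end{theorem}

For any extension $Z$ of $Y$, define
\[
S_t(q)=\log u(\pi q,\pi g_tq;\lambda^+(q)).
\]
By \eqref{eq:u}, this descends to an additive cocycle over the flow on $\Omega$, and $|S_t|\le2\delta|t|$. Hence $\int S_t\,d\mv=t\,h(Z|Y)$ for a number $h(Z|Y)$, which we call the \emph{relative entropy}. The main step is the following rigidity statement.

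\begin{proposition}[Positivity of relative entropy]
\label{prop:positive}
If $Z\ne Y$, then $h(Z|Y)>0$.
\end{proposition}

\subsection{Two lemmas}
We use Rohlin's theory of conditional measures \cite{Rohlin}.

\begin{lemma}[Absence of atoms]
\label{lem:atoms}
If $Z\ne Y$, then almost every conditional measure of $z_*\nu^o$ over $Y$ is nonatomic.
\end{lemma}

\begin{proof}
By \eqref{eq:bayes}, the conditional measures for different basepoints are equivalent. The set of points of $Z$ that are atoms of their conditional measures is therefore $\Gamma$-invariant modulo null sets. By ergodicity, it is null or conull. Suppose that it is conull. Then, modulo null sets, $Z$ has a countable Borel partition $\{E_j\}$ in which each $E_j$ meets each fiber of $Z\to Y$ at most once.

Choose $\lambda,\lambda'$ with law $\nu^o$, conditionally independently over $Y$. Since $Z\ne Y$, the event $z(\lambda)\ne z(\lambda')$ has positive probability, and we condition on it. Choose independently $\eta$ with law $\nu^o$ and $s$ uniform in $[0,1]$. Let $q\in\cQ$ be the point with
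\[
\lambda^+(q)=\lambda,\qquad\lambda^-(q)=\eta,\qquad\ext_{\pi q}(\eta)=e^{2s}\ext_o(\eta),
\]
and define $q'$ in the same way from $\lambda',\eta,s$. The laws of $q$ and $q'$ are absolutely continuous with respect to the Masur--Veech measure. Since $\mv$ is invariant, there is $\epsilon>0$ such that
\[
\mathbb P(g_{-t}q\in A)+\mathbb P(g_{-t}q'\in A)<1/4
\]
for all $t$ and all $A\subset\Omega$ with $\mv(A)<\epsilon$.

Choose $R$ with $\mv(K_R)>1-\epsilon$. By \eqref{eq:marginal}, there are finitely many disjoint compact sets $C_j\subset\pml^*\cap z^{-1}(E_j)$ such that the image $A\subset\Omega$ of
\[
\Bigl\{p\in\cQ\Bigm|\pi p\in B(o,R+1),\ \lambda^+(p)\notin\bigcup\nolimits_jC_j\Bigr\}
\]
has measure less than $\epsilon$. By compactness, there is $c>0$ such that $I\ge c$ on $C_j\times C_k$ whenever $j\ne k$.

For each $t$, with probability greater than $1/2$, the point $g_{-t}q$ lies in $K_R$ and neither $g_{-t}q$ nor $g_{-t}q'$ lies in $A$. Moreover, almost surely as $t\to\infty$,
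\[
d_T(\pi g_{-t}q,\pi g_{-t}q')\to0,\qquad
\theta_t:=\frac{i(\lambda,\lambda')^2}{\ext_{\pi g_{-t}q}(\lambda)\ext_{\pi g_{-t}q'}(\lambda')}=e^{-4t}\theta_0\to0.
\]
The first limit is \eqref{eq:asymptotic}. Hence, for large $t$, with positive probability there is $\gamma\in\Gamma$ such that $\gamma\pi g_{-t}q$ and $\gamma\pi g_{-t}q'$ lie in $B(o,R+1)$, both $\gamma\lambda$ and $\gamma\lambda'$ lie in $\bigcup_jC_j$, and
\[
I(\gamma\lambda,\gamma\lambda')\le e^{4R+4}\theta_t<c.
\]
Then $\gamma\lambda$ and $\gamma\lambda'$ lie in the same $C_j$. They also have the same image in $Y$, so $z(\gamma\lambda)=z(\gamma\lambda')$. By equivariance, $z(\lambda)=z(\lambda')$, a contradiction.
\end{proof}

Fix $R$ so that $K=K_R$ has measure at least $3/4$. For $t\ge0$ and $s\in\R$, put
\[
W(t,s)=\{q\in K\cap g_{-t}K\mid S_t(q)\le s\}.
\]

\begin{lemma}[Growth of the cocycle]
\label{lem:growth}
There is $C$ such that $\mv(W(t,s))\le Ce^s$ for all $t$ and $s$. If $Z\ne Y$, then $\mv(W(t,s))\to0$ as $t\to\infty$ for each fixed $s$.
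\end{lemma}

\begin{proof}
A point of $W(t,s)$ has a lift $q$ with $\pi q\in B(o,R)$ and $\pi g_tq\in B(\gamma o,R)$ for some $\gamma$ in the set
\[
\Gamma_t=\{\gamma\mid d_T(o,\gamma o)\le t+2R\}.
\]
Its endpoint $\lambda^+(q)$ belongs to both of the sets
\[
\Sh_\gamma=\{\lambda\mid\ext_{\gamma o}(\lambda)\le e^{4R-2t}\ext_o(\lambda)\},\qquad
U_\gamma=\{\lambda\mid u(o,\gamma o;\lambda)\le e^{s+4\delta R}\}.
\]
By \eqref{eq:marginal},
\begin{equation}
\label{eq:W}
\mv(W(t,s))\le C\,\nu^o\Bigl(\bigcup\nolimits_{\gamma\in\Gamma_t}\Sh_\gamma\cap U_\gamma\Bigr).
\end{equation}

Let $E\subset Z$ satisfy $\E^o[1_E\mid Y]\le b$. Formula \eqref{eq:bayes} gives $\nu^{\gamma o}(E\cap U_\gamma)\le be^{s+4\delta R}$. On $\Sh_\gamma$, we have $\nu^o\le e^{2\delta R-\delta t}\nu^{\gamma o}$ by \eqref{eq:RN}. Therefore
\begin{equation}
\label{eq:one}
\nu^o(\Sh_\gamma\cap U_\gamma\cap E)\le Cb\,e^{s-\delta t}.
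\end{equation}
Taking $E=Z$ and summing with \eqref{eq:count} proves the first assertion.

Suppose that $Z\ne Y$, and let $M\ge1$ be an integer. By Lemma~\ref{lem:atoms}, there is a partition $E_1,\dots,E_M$ of $Z$ with $\E^o[1_{E_j}\mid Y]=1/M$. Choose compact sets $C_j\subset\pml^*\cap z^{-1}(E_j)$ whose union has $\nu^o$-measure at least $1-1/M$.

For $\lambda,\lambda'\in\Sh_\gamma$, Minsky's inequality at $\gamma o$ gives $I(\lambda,\lambda')\le e^{8R-4t}$. Thus, once $t$ is large, each $\Sh_\gamma$ meets at most one of the $C_j$. For each $\gamma$, we apply \eqref{eq:one} to the corresponding $E_j$ alone. Then \eqref{eq:W} and \eqref{eq:count} give
\[
\limsup_{t\to\infty}\mv(W(t,s))\le C(1+e^s)/M,
\]
with $C$ independent of $M$. Letting $M\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:positive}}
Fix $t>0$. The map $g_t$ is ergodic because the flow is mixing. Let $K^{(n)}$ be the set of points of $K$ whose first return to $K$ under $g_t$ occurs at the $n$-th iterate. Kac's formula gives
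\[
\sum_{n\ge1}n\,\mv(K^{(n)})=1,\qquad
t\,h(Z|Y)=\sum_{n\ge1}\int_{K^{(n)}}S_{nt}\,d\mv.
\]
Since $K^{(n)}\subset K\cap g_{-nt}K$, Lemma~\ref{lem:growth} bounds the negative parts:
\[
\int_{K^{(n)}}S_{nt}^-\,d\mv
\le\int_0^\infty\min\{\mv(K^{(n)}),Ce^{-s}\}\,ds
\le n\,\mv(K^{(n)})+Ce^{-n}.
\]
Their sum is at most $1+C$, independently of $t$.

The set $K^{(1)}=K\cap g_{-t}K$ has measure at least $1/2$. Hence, for every $s>0$,
\[
t\,h(Z|Y)\ge s\bigl(1/2-\mv(W(t,s))\bigr)-1-C.
\]
Take $s>4(1+C)$, and then take $t$ so large that $\mv(W(t,s))<1/4$. The right-hand side is positive. \qed

\subsection{Proof of Theorem~\ref{thm:criterion}}
Let $Z$ be the space of ergodic components of $N$. It extends $Y$, since $N$ acts trivially on $Y$. Suppose that $Z\ne Y$, so that $h=h(Z|Y)>0$. Birkhoff's theorem, \eqref{eq:asymptotic}, and \eqref{eq:u} give
\[
\frac1n\log u(o,\ray^\lambda(n);\lambda)\to h
\]
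for almost every $\lambda$.

For $\sigma\in N$, the measures $\nu^{\sigma\gamma o}$ and $\nu^{\gamma o}$ agree on $N$-invariant sets. Thus $u(o,\gamma o;\cdot)$ depends only on the coset $c=N\gamma=\gamma N$, and we denote it by $u_c$.

Choose $\epsilon>0$ so small that $b=h-(1+2\delta)\epsilon>\epsilon$. Replace $A_n(y)$ by the empty set whenever it has more than $e^{\epsilon n}$ elements. By (ii) and \eqref{eq:u}, almost every $\lambda$ belongs to
\[
D_n=\{\lambda\mid u_c(\lambda)\ge e^{bn}\text{ for some }c\in A_n(y(\lambda))\}
\]
for all large $n$. On the other hand, $\E^o[u_c\mid Y]=1$, so
\[
\nu^o(D_n)\le e^{-bn}\int\sum_{c\in A_n(y(\lambda))}u_c(\lambda)\,d\nu^o(\lambda)
=e^{-bn}\int\#A_n(y(\lambda))\,d\nu^o(\lambda)\le e^{(\epsilon-b)n}.
\]
This tends to zero, a contradiction. \qed

\section{Kernels of integral representations}
\label{sec:kernel}

Let $\rho$ be as in Theorem~\ref{thm:kernel}. The eigenvalues of the images of Dehn twists are roots of unity in every genus. Indeed, for $g\ge3$, Dehn twists have translation length zero in every isometric action of $\Gamma$ on a complete $\operatorname{CAT}(0)$ space \cite{Bridson}. For the action on $\GL_d(\R)/\mathrm O(d)$, this says that the eigenvalues have modulus one. Kronecker's theorem then applies.

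Sections~\ref{subsec:norms} and~\ref{subsec:flags} use only this property of $\rho$. They do not use \eqref{eq:count} and are also valid for punctured surfaces.

\subsection{Admissible norms}
\label{subsec:norms}
A family of norms $\|\cdot\|_x$ on $\R^d$, indexed by $x\in\teich_g$, is \emph{admissible} if
\[
\|\rho(\gamma)v\|_{\gamma x}=\|v\|_x,\qquad
\|v\|_{x'}\le e^{Cd_T(x,x')}\|v\|_x.
\]
Two admissible families are uniformly comparable on $\Gamma o$. By \eqref{eq:depth}, they agree up to a factor $e^{o(t)}$ along almost every ray.

\begin{lemma}
\label{lem:norms}
An admissible family exists.
\end{lemma}

\begin{proof}
Let $|\cdot|$ be a Euclidean norm. It suffices to prove the operator norm bound
\begin{equation}
\label{eq:moderate}
|\rho(\gamma)|\le Ce^{Cd_T(o,\gamma o)},
\end{equation}
for then $\|v\|_x=\sup_\gamma e^{-Cd_T(x,\gamma o)}|\rho(\gamma)^{-1}v|$ is finite and admissible.

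We use the augmented marking complex, which is equivariantly quasi-isometric to $(\teich_g,d_T)$ by \cite{Durham}. A vertex $(\mu,D)$ consists of a complete clean marking $\mu$ and an integer depth $D_\alpha\ge0$ for each base curve $\alpha$. An edge does one of three things: it changes one depth by one; it twists or half-twists $\mu$ at most $e^{D_\alpha}$ times about $\alpha$; or it flips a base curve of depth zero to a new base curve of depth zero.

The ordinary marking graph is locally finite, and $\Gamma$ acts on it with finite stabilizers and finitely many orbits. Hence there is an equivariant family of norms $|\cdot|_\mu$, and the norms of markings at bounded distance are uniformly comparable. Write $T^n=\prod_\alpha T_\alpha^{n_\alpha}$ for a multitwist about the base curves of $\mu$, and define
\[
|v|^{(k)}_{\mu,D}=\max\{|v|_{T^n\mu}\mid|n_\alpha|\le ke^{D_\alpha}\text{ for all }\alpha\}\qquad(k=1,3).
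\]
Let $(\mu',D')$ be adjacent to $(\mu,D)$. For each of the three types of edge, every marking used in $|\cdot|^{(1)}_{\mu',D'}$ is at bounded distance from one used in $|\cdot|^{(3)}_{\mu,D}$. Thus $|v|^{(1)}_{\mu',D'}\le C|v|^{(3)}_{\mu,D}$.

We claim that $|v|^{(3)}_{\mu,D}\le C|v|^{(1)}_{\mu,D}$. There is $p\ge1$ such that $U^p$ is unipotent for every $U=\rho(T_\alpha)$. On each residue class modulo $p$, the map $n\mapsto U^n$ is a polynomial of degree less than $d$. If $M\ge2pd$, we interpolate at $d$ points of that class in $[-M,M]$ with spacing at least $M/(2d)$. This writes each $U^n$ with $|n|\le3M$ as a combination of $d$ powers $U^j$, $|j|\le M$, with bounded coefficients. If $M<2pd$, we use instead that $U^{\pm1}$ has uniformly bounded operator norm for $|\cdot|_\mu$. Since $|v|_{T^n\mu}=|\rho(T^n)^{-1}v|_\mu$ and the twists commute, the claim follows by treating one base curve at a time, with $M=e^{D_\alpha}$.

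The equivariant norms $|\cdot|^{(1)}_{\mu,D}$ therefore change by a bounded factor along each edge. The quasi-isometry now gives \eqref{eq:moderate}.
\end{proof}

\subsection{Oseledets flags}
\label{subsec:flags}
Fix an admissible family and a Euclidean norm $|\cdot|$. Apply the Oseledets theorem to the flat bundle defined by $\rho$ over $\cQ/\Gamma'$, where $\Gamma'$ is a torsion-free subgroup of finite index. Admissibility gives the integrability condition. The exponents $\chi_1<\dots<\chi_r$ and their multiplicities are invariant under $\Gamma$ and the flow, so they are constant almost everywhere. For almost every $q$, there is a splitting $\R^d=\bigoplus_jV_j$ such that
\[
\Bigl\|\sum\nolimits_jv_j\Bigr\|_{\pi g_tq}=e^{o(t)}\max_je^{\chi_jt}|v_j|\qquad(t\to+\infty),
\]
uniformly in $v_j\in V_j$. Put $F_j=V_1\oplus\dots\oplus V_j$.

For a flag $F=(F_j)$ with these dimensions, let $p_j$ be the orthogonal projection onto $F_j\cap F_{j-1}^\perp$, and set
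\[
|v|_{F,t}=\Bigl(\sum\nolimits_je^{2\chi_jt}|p_jv|^2\Bigr)^{1/2}.
\]
Using another splitting of the same flag changes this norm by a factor bounded for $t\ge0$, because the change of coordinates is block triangular. By \eqref{eq:asymptotic}, for almost every $\lambda$ there is therefore a flag $F$ with
\begin{equation}
\label{eq:regular}
\sup_{v\ne0}\Bigl|\log\frac{\|v\|_{\ray^\lambda(t)}}{|v|_{F,t}}\Bigr|=o(t).
\end{equation}
This flag is unique, since $F_j$ consists of the vectors of growth rate at most $\chi_j$.

Let $\cE_\rho$ be the set of $\lambda\in\pml^*$ for which \eqref{eq:depth} and \eqref{eq:regular} hold. It is conull, and it is invariant by \eqref{eq:asymptotic}. The pairs $(\lambda,F)$ satisfying these conditions form a Borel graph. Thus $\cE_\rho$ is Borel, and $\lambda\mapsto F$ is an equivariant Borel map. It agrees with the map $\cF_\rho$ of the introduction, because $\|v\|_{\gamma_to}=\|\rho(\gamma_t)^{-1}v\|_o$ and $d_T(\gamma_to,\ray^\lambda(t))=o(t)$.

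\subsection{Proof of Theorem~\ref{thm:kernel}}
Let $Y$ be the factor defined by $\cF_\rho$. The group $N$ acts trivially on it. For $\epsilon>0$, let $A_n(F)$ be the set of cosets $\gamma N$ such that
\[
e^{-\epsilon n}|v|_{F,n}\le\|v\|_{\gamma o}\le e^{\epsilon n}|v|_{F,n}\quad\text{for all }v.
\]
This condition depends only on $\rho(\gamma)$ and is closed in $F$. For $\lambda\in\cE_\rho$ and large $n$, the set $A_n(\cF_\rho(\lambda))$ contains $\gamma_nN$, and $d_T(\gamma_no,\ray^\lambda(n))\le\epsilon n$.

If $\gamma N$ and $\gamma'N$ both belong to $A_n(F)$, then
\begin{equation}
\label{eq:close}
\|\rho(\gamma^{-1}\gamma')w\|_o=\|\rho(\gamma')w\|_{\gamma o}
\le e^{2\epsilon n}\|\rho(\gamma')w\|_{\gamma'o}=e^{2\epsilon n}\|w\|_o.
\end{equation}
The entries of the integer matrix $\rho(\gamma^{-1}\gamma')$ are thus at most $Ce^{2\epsilon n}$ in absolute value. Consequently,
\[
\#A_n(F)\le C\,[\ker\rho:N]\,e^{2d^2\epsilon n}.
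\]
Since $\epsilon$ is arbitrary, Theorem~\ref{thm:criterion} applies. \qed

\section{The Torelli group and the Johnson filtration}
\label{sec:torelli}

Let $\rho$ be the action on $H^1(\Sigma_g;\Z)$. Its kernel is $\tor_g$, and Dehn twists act unipotently. We identify $\Sieg$ with the space of Euclidean norms on $H^1(\Sigma_g;\R)$ compatible with the cup product, so that $\Pi(x)$ is the Hodge norm $\|\cdot\|_x$. The invariant distance on $\Sieg$ is bi-Lipschitz to $\sup_v|\log(\|v\|/\|v\|')|$. The period map does not increase the Kobayashi distance, so the Hodge norms are admissible. We take $|\cdot|=\|\cdot\|_o$, $\cE=\cE_\rho$, and $\cF=\cF_\rho$.

The corresponding cocycle is the plus part of the Kontsevich--Zorich cocycle over the principal stratum. Bell, Delecroix, Gadre, Guti\'errez-Romo, and Schleimer \cite{BDGGS} proved that the plus spectrum is simple on every component of every stratum of quadratic differentials. Hence there are $2g$ distinct exponents, and $\chi_{2g+1-j}=-\chi_j$. The cup product is bounded by the product of the Hodge norms at any point. It follows that $F_{2g-j}$ is the symplectic complement of $F_j$. Thus $\cF(\lambda)$ is the same datum as the complete isotropic flag $F_1\subset\dots\subset F_g$.

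\subsection{Proof of Theorem~\ref{thm:torelli}}
Assertion (b) is a case of Theorem~\ref{thm:kernel}.

Let $F=\cF(\lambda)$, and put $e_j=F_j\cap F_{j-1}^\perp$. The Hodge star at $o$ exchanges the lines $e_j$ and $e_{2g+1-j}$. The map $a_t$ that multiplies each $e_j$ by $e^{-\chi_jt}$ is therefore symplectic. The curve
\[
c_F(t)=a_t\Pi(o)=|\cdot|_{F,t}
\]
is a geodesic ray in $\Sieg$ ending in the open chamber $F$, and its speed is independent of $F$. By \eqref{eq:regular}, the distance from $\Pi(\ray^\lambda(t))$ to $c_F(t)$ is $o(t)$. Together with \eqref{eq:asymptotic}, this proves (a).

Suppose that $d_{\tor_g}(\ray^\lambda(t),\ray^{\lambda'}(t))=o(t)$. Since $\Pi$ is Lipschitz and $\tor_g$-invariant, the rays $c_{\cF(\lambda)}$ and $c_{\cF(\lambda')}$ are sublinearly close. They have the same initial point and $\Sieg$ is nonpositively curved, so they coincide. Hence $\cF(\lambda)=\cF(\lambda')$.

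Conversely, suppose that the flags agree. Let $\gamma_to$ and $\gamma_t'o$ be orbit points nearest to $\ray^\lambda(t)$ and $\ray^{\lambda'}(t)$. As in \eqref{eq:close}, the matrix $\rho(\gamma_t^{-1}\gamma'_t)$ has norm $e^{o(t)}$. By the theorem of Lubotzky, Mozes, and Raghunathan \cite{LMR}, the word length of $A\in\Sp(2g,\Z)$ is $O(1+\log|A|)$ for $g\ge2$. Modulo $\tor_g$, the element $\gamma_t^{-1}\gamma_t'$ is therefore a word of length $o(t)$ in the generators of $\Gamma$. Thus $d_{\tor_g}(\gamma_to,\gamma'_to)=o(t)$, and \eqref{eq:depth} gives (c). \qed

\subsection{Proof of Corollary~\ref{cor:components}}
The group $\Sp(2g,\Z)$ fixes no flag, so the factor defined by $\cF$ is not a point. Lemma~\ref{lem:atoms}, with $Y$ a point, shows that it has no atoms.

The closed Siegel disk is the closure of $\Sieg$ in the complex Lagrangian Grassmannian, where $\Pi(x)$ is the subspace $H^{1,0}(x)$. The point $a_t^{-1}\Pi(\ray^\lambda(t))$ is at distance $o(t)$ from $\Pi(o)$. It is thus the graph of a linear map of norm at most $e^{o(t)}$ from $F_g\otimes\mathbb C$ to $F_g^\perp\otimes\mathbb C$. Applying $a_t$ multiplies this norm by at most $e^{-2\chi_{g+1}t}$, and $\chi_{g+1}>0$. Hence $\Pi(\ray^\lambda(t))\to F_g\otimes\mathbb C$. The same argument applies to rays from other basepoints.

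Let $\chi$ be the sum of the positive exponents. For the principal stratum, the formula of Eskin, Kontsevich, and Zorich \cite[Theorem~2]{EKZ} reads
\[
\chi=\frac{5(g-1)}{18}+\frac{\pi^2}{3}c_{\mathrm{area}},
\]
where the Siegel--Veech constant $c_{\mathrm{area}}$ is nonnegative. Therefore $(g+1)\chi>\delta$ for $g\ge21$.

Let $\ell^x$ be the probability measure on the real Lagrangian Grassmannian that is invariant under the stabilizer of $\Pi(x)$ in $\Sp(2g,\R)$. The tangent space at $L$ is $\operatorname{Sym}^2L^*$, so
\[
\frac{d\ell^x}{d\ell^o}(L)=\left(\frac{\|\omega_L\|_o}{\|\omega_L\|_x}\right)^{g+1},
\]
where $\omega_L$ generates $\bigwedge^gL$. For $L=F_g(\lambda)$ and $x=\gamma_no$, this equals $e^{(g+1)\chi n+o(n)}$ by \eqref{eq:regular}.

Choose $\epsilon>0$ and $b$ with $(1+\epsilon)\delta<b<(g+1)\chi$. For all large $n$, the subspace $F_g(\lambda)$ belongs to
\[
\bigcup_{d_T(o,\gamma o)\le(1+\epsilon)n}\Bigl\{L\Bigm|\frac{d\ell^{\gamma o}}{d\ell^o}(L)\ge e^{bn}\Bigr\}.
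\]
By Markov's inequality and \eqref{eq:count}, this set has $\ell^o$-measure at most $Ce^{((1+\epsilon)\delta-b)n}$. The Borel--Cantelli lemma shows that $F_g$ takes values in a Lebesgue null set. The same then holds for $\cF$. \qed

\subsection{Proof of Corollary~\ref{cor:johnson}}
\label{subsec:johnson}
Let $P_k$ be the largest $k$-step nilpotent quotient of $\pi_1(\Sigma_g)$. It is torsion-free \cite{Labute}, and by definition $\cJ_k$ is the kernel of $\Gamma\to\operatorname{Out}(P_k)$. Let $\mathfrak n$ be the Mal'cev Lie algebra of $P_k$. Choose a faithful rational representation of the algebraic $\mathbb Q$-group $\operatorname{Aut}(\mathfrak n)/\operatorname{Inn}(\mathfrak n)$. The group $\operatorname{Aut}(P_k)$ preserves the lattice spanned by $\log P_k$, so its image in this representation also preserves a lattice \cite[\S7]{Borel}. We obtain a homomorphism $\rho_k\colon\Gamma\to\GL_d(\Z)$.

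The automorphisms of $P_k$ that are inner on $\mathfrak n$ form a discrete subgroup of $\operatorname{Inn}(\mathfrak n\otimes\R)$ containing the cocompact subgroup $\operatorname{Inn}(P_k)$. Hence $\cJ_k$ has finite index in $\ker\rho_k$. A mapping class that is unipotent on $H_1(\Sigma_g;\mathbb Q)=\mathfrak n/[\mathfrak n,\mathfrak n]$ is unipotent on $\mathfrak n$, and hence under $\rho_k$. This applies to Dehn twists, so Theorem~\ref{thm:kernel} gives the first assertion.

Let $g\ge3$ and $H=H_1(\Sigma_g;\Z)$. The Johnson homomorphism \cite{Johnson} identifies $\tor_g/\cJ_2$ equivariantly with the free abelian group $\bigwedge^3H/H$. The map $a\mapsto\log\rho_2(a)$ is additive, injective on this group, and takes values in rational matrices. It therefore extends to an equivariant linear embedding of $V=(\bigwedge^3H/H)\otimes\R$ in $\operatorname{End}(\R^d)$.

Suppose that $\tor_g$ and $\cJ_2$ have the same invariant sets. Then $\rho_2(\tor_g)$ fixes almost every flag $F=\cF_{\rho_2}(\lambda)$, so every $X\in V$ preserves $F$. Such an $X$ has bounded operator norm for $|\cdot|_{F,t}$, $t\ge0$. By \eqref{eq:regular}, the norm of $\rho_2(\gamma_t)^{-1}X\rho_2(\gamma_t)$ is at most $e^{o(t)}$. Thus $\gamma_t^{-1}$ has subexponential norm on $V$.

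However, $\bigwedge^3H\otimes\R\cong(H\otimes\R)\oplus V$. The top exponent of the left-hand side is $\chi_{2g}+\chi_{2g-1}+\chi_{2g-2}$, which exceeds the top exponent $\chi_{2g}$ of $H\otimes\R$ because $g\ge3$. Hence $V$ has a positive exponent, a contradiction. \qed

\section{Ergodicity and function theory}
\label{sec:ergodic}

\subsection{Proof of Theorem~\ref{thm:ergodic}}
Since $N$ is normal, $d_N$ is invariant under the diagonal action of $\Gamma$. Put
\[
a(t)=\int_\Omega d_N(\pi q,\pi g_tq)\,d\mv(q).
\]
By Kingman's theorem and \eqref{eq:asymptotic}, both $a(t)/t$ and, for almost every $\lambda$, the ratio $d_N(o,\ray^\lambda(t))/t$ converge to one constant $\ell\ge0$.

Suppose that $\ell=0$. Take $Y$ to be a point and $A_n=\{\gamma N\mid d_T(o,\gamma o)\le\epsilon n\}$. By \eqref{eq:count}, $\#A_n\le Ce^{\delta\epsilon n}$. By \eqref{eq:depth} and $\ell=0$, the coset $\gamma_nN$ lies in $A_n$ for large $n$. Since $\epsilon$ is arbitrary, Theorem~\ref{thm:criterion} shows that $N$ is ergodic.

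For the converse, we adapt the arguments of \cite{LS,KL}. For a bounded uniformly continuous function $\varphi$ on $\teich_g$, set
\[
M_T^x\varphi(\lambda)=\frac1T\int_0^T\varphi(\ray_x^\lambda(t))\,dt.
\]
By \eqref{eq:asymptotic}, $M^x_T\varphi-M^o_T\varphi\to0$ boundedly on $\pml^*$. Fix a free ultrafilter on the positive integers, and let $M\varphi\in L^\infty(\nu^o)$ be the weak-$*$ limit of $M_T^o\varphi$ along it. The operator $M$ is linear, positive, unital, and independent of $o$. It is therefore $\Gamma$-equivariant.

Now suppose that $N$ is ergodic. Then $M\varphi$ is a constant whenever $\varphi$ is $N$-invariant. For $\psi\in\ell^\infty(\Gamma/N)$, the function
\[
\widetilde\psi(x)=\frac{\sum_\gamma e^{-2\delta d_T(x,\gamma o)}\psi(\gamma N)}{\sum_\gamma e^{-2\delta d_T(x,\gamma o)}}
\]
is well defined by \eqref{eq:count}. It is bounded, Lipschitz, and $N$-invariant. The map $\psi\mapsto M\widetilde\psi$ is an invariant mean, so $\Gamma/N$ is amenable.

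Next put $\varphi_{x,x'}=d_N(x,\cdot)-d_N(x',\cdot)$ and $f(x,x')=M\varphi_{x,x'}\in\R$. The function $f$ is antisymmetric, $\Gamma$-invariant, and bounded by $d_T(x,x')$. The map $q\mapsto-g_1q$ preserves $\mv$ and exchanges $\pi q$ and $\pi g_1q$. Hence
\begin{equation}
\label{eq:zero}
\int_\Omega f(\pi q,\pi g_1q)\,d\mv(q)=0.
\end{equation}
On the other hand, flow invariance gives
\begin{equation}
\label{eq:speed}
\int_\Omega M_T^{\pi q}\varphi_{\pi q,\pi g_1q}(\lambda^+(q))\,d\mv(q)
=\frac1T\int_0^T\bigl(a(t)-a(t-1)\bigr)\,dt\to\ell.
\end{equation}

We claim that the ultralimit of the left-hand side of \eqref{eq:speed} is the integral in \eqref{eq:zero}. Choose a measurable lift of $\Omega$ to $\cQ$. By dominated convergence, we may replace $M_T^{\pi q}$ by $M_T^o$. The map $(x,x')\mapsto\varphi_{x,x'}$ is Lipschitz for the supremum norm. Up to an arbitrarily small error, we may therefore discard a set of small measure and replace $(\pi q,\pi g_1q)$ by a function with finitely many values. On each level set of this function, the distribution of $\lambda^+$ is a finite measure absolutely continuous with respect to $\nu^o$. Weak-$*$ convergence now proves the claim. Thus $\ell=0$.

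Finally, if $N$ is not ergodic, we apply Lemma~\ref{lem:atoms} to its space of ergodic components, with $Y$ a point. This gives the last assertion. \qed

\subsection{Proof of Theorem~\ref{thm:pluri}}
Let $P=\{p_0,p_1,p_2\}\subset\Sigma_g$ be the set of punctures, and choose a disk containing $P$. For $j=1,2$, let $c_j\in H_1(\Sigma_g,P;\Z)$ be the class of an arc from $p_0$ to $p_j$ in this disk. Let $G$ be the group of pure mapping classes of $\Sigma_{g,3}$ that fix $c_1$ and $c_2$. Pushing the points $p_j$ along loops with homology classes $b_j$ fixes the subspace $H=H_1(\Sigma_g;\R)$ of $H_1(\Sigma_g,P;\R)$. It changes $c_j$ by $b_j-b_0$, up to a sign convention.

\subsubsection*{The group $G$ is not ergodic}
Dehn twists act unipotently on $H_1(\Sigma_g,P;\Z)$, so \S\S\ref{subsec:norms}--\ref{subsec:flags} apply to this representation. Its exponents are those of $H$ together with those of the quotient by $H$. The latter vanish, since the quotient has finite monodromy. The former are simple by \cite{BDGGS}, applied to the principal stratum with three simple poles. The top exponent is therefore positive, simple, and attained in $H$. The vectors of smaller growth rate form a hyperplane $F(\lambda)$, which depends equivariantly on $\lambda$ and does not contain $H$.

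The nonzero subspace
\[
\Theta(\lambda)=\{(s_1,s_2)\in\R^2\mid s_1c_1+s_2c_2\in F(\lambda)\}
\]
is a measurable $G$-invariant function of $\lambda$. If it were constant almost everywhere, some nonzero $c=s_1c_1+s_2c_2$ would lie in almost every $F(\lambda)$. The same would then hold for every image of $c$ under the mapping class group. By pushing $p_1$ or $p_2$, we see that the differences of these images span a space containing $H$. Thus $H\subset F(\lambda)$, a contradiction.

\subsubsection*{Invariant bounded pluriharmonic functions are constant}
Let $f$ be a $G$-invariant bounded pluriharmonic function on $\teich_{g,3}$. The forgetful map $\teich_{g,3}\to\teich_g$ is a holomorphic submersion. Its fiber over $X$ is the universal cover of the complement of the diagonals in $X^3$, and the deck group is the pure surface braid group. The kernel of the surjection from this group to $H_1(X^3;\Z)$ lies in $G$.

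Hence the restriction of $f$ to the fiber descends to the complement of an analytic hypersurface in the universal abelian cover of $X^3$. Being bounded, it extends across the hypersurface and is harmonic for the lift of a K\"ahler metric on $X^3$. Abelian covers of compact manifolds carry no nonconstant bounded harmonic functions \cite{LS}. Thus $f$ is constant on each fiber and descends to a bounded pluriharmonic function $f_0$ on $\teich_g$.

The group $G$ contains all mapping classes supported outside the disk, so it surjects onto $\Gamma$. Therefore $f_0$ is $\Gamma$-invariant. Since $\Gamma$ acts ergodically, $f_0$ is constant by the result of \cite{MiyachiSurvey} recalled in the introduction. \qed

\end{document}
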